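# Geometric coordinates for relativistic membranes with applications to stable singularity formation and continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $d\ge 2$ spatial dimensions, we study relativistic membranes, that is, timelike minimal hypersurfaces of Minkowski space. For open sets of smooth data without symmetry, we prove that the curvature blows up in finite time, and that the solution nevertheless continues past the blowup as a smooth parametrized wave front. The continuation is unique and stable. In particular, swallowtails form stably, and every nearly round sphere collapses, turns inside out, and re-emerges as a smooth embedded sphere. The same theorem yields stable blowup of the density for the Chaplygin gas with vorticity. As in Speck's work on transport operators, the singularity is a degeneration of coordinates carried by a flow, and the solution stays smooth relative to these coordinates. The new features are that **i)** the degeneration may have any corank and **ii)** the energy estimates pass through the singular set instead of stopping at it.

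## 1. Introduction

A timelike hypersurface of Minkowski space with zero mean curvature is the history of a relativistic membrane. Its equation is one of the basic geometric quasilinear wave equations. Small perturbations of a plane exist globally [Br, Li], but large solutions can break down: a round sphere released from rest shrinks to a point. The equation is linearly degenerate, so the theory of shock formation does not describe this breakdown.

For strings ($d=1$), explicit formulas show that the typical first singularity is a swallowtail and that the string passes through it. For $d\ge2$, Eggers, Hoppe, Hynek, and Suramlishvili [EH, EHHS] predicted swallowtails by formal analysis. To our knowledge, two questions have remained open. Is any singularity of a membrane stable under smooth perturbations without symmetry? Can such perturbed solutions be continued past their singularities? We answer both affirmatively. Theorem 10.1 is the complete statement.

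**Theorem 1.1 (Stable singularities of membranes; very rough version).** *Suppose that at its first singular time a membrane is a smooth wave front, meaning that its position and unit normal together form a smooth immersion. Then it continues past that time. All nearby membranes also become singular, with unbounded scalar curvature, and also continue. This applies to round spheres and to membranes that form swallowtails.*

**Remark 1.2 (What is not claimed).** We do not show that every first singularity is a wave front. The continuation is obtained only while the singular points are spacelike in the sense of Definition 2.1, and uniqueness is asserted among smooth solutions of the gauge-fixed equation (2.1). The number of derivatives in the smallness assumption depends on the unperturbed solution.

### 1.1. Outline

Section 2 sets up the equations. Section 3 contains the geometric constructions, and Section 4 the basic energy inequality. In Sections 5–7 we introduce approximate solutions and estimate them up to top order. We pass to the limit in Section 8, describe the singular set in Section 9, and prove the main theorem in Section 10.

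### 1.2. The role of the geometric coordinates

We adapt two ideas from Speck's proof of shock formation for a transport equation coupled to a symmetric hyperbolic system [Sp].

The first is to work in coordinates carried by the transport operator, in which nothing blows up. The singularity is recorded by the vanishing of a scalar $\mu$ that measures the degeneracy of the change to Cartesian coordinates. Here the transport operator is the normal flow of the membrane. If $X(t,a)$ is the position of the point labeled $a$, then $\mu$ is the least singular value of $dX$.

The second concerns regularity. The symmetric hyperbolic variables $u$ satisfy a system whose coefficients depend on $dX$, so commuting only with geometric derivatives loses a derivative. In [Sp] such a loss is avoided by taking one Cartesian derivative first, at the price of factors $\mu^{-1}$. At top order, this amounts to replacing a high derivative $Z^Iu$ by
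$$Z^Iu-\nabla u\cdot Z^IX, \tag{1.1}$$
where $\nabla u$ is the Cartesian gradient. In the form (1.1), the device is Alinhac's good unknown [Al1].

### 1.3. A more precise statement

**Theorem 1.3 (Stability through the singular set; rough version).**

*Assumptions.* $\bar X$ is a smooth solution of the membrane equation on $[0,\bar T]$, and every point at which $d\bar X$ fails to be injective is spacelike.

*Conclusions.* The solution extends smoothly beyond $\bar T$. Nearby data launch unique smooth solutions on all of $[0,\bar T]$. Near a singular point of corank $q$, their singular set consists of $q$ Lipschitz graphs $t=t_j(a)$, and their scalar curvature satisfies
$$-\mathrm{Scal}\approx \prod_{j}|t-t_j|^{-2}\cdot\max_j|t-t_j|^{-2}.$$

### 1.4. The new ideas in the proof

In [Sp] the singular terms are absorbed by fluxes through the characteristics. This requires the transport speed to be strictly the fastest. Here all Cartesian speeds coalesce at the singularity, and we must also cross it. We use three ingredients.

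- **A cancellation valid in every corank.** After the substitution (1.1), the terms that lose a derivative cost only $\mu^{-1}$, even when several singular values of $dX$ vanish together (Lemma 3.1).
- **A weight that crosses the singular set.** We switch off (1.1) where $\mu\lesssim\delta$. We then construct a weight $e^{-\gamma\Psi}$, where $\Psi$ grows at the rate $(\mu+\delta)^{-1}$ along all characteristics but has size only $O(\log\delta^{-1})$ (Lemma 3.4).
- **Convergence by interpolation.** In the layer $\mu\lesssim\delta$, a high-order damping term controls the lost derivative. The damped solutions grow at most like a fixed power of $\delta^{-1}$ in every Sobolev norm, while their differences in $L^2$ are bounded by a much larger power of $\delta$. Hence they converge in $C^\infty$.

### 1.5. Relation to earlier work

**1.5.1. One spatial dimension.** Nguyen and Tian [NT] proved that closed strings in $\mathbb R^{1+2}$ always become singular, and they described the generic singularities. Blowup of the density for the one-dimensional Chaplygin gas is analyzed in [KWZ].

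**1.5.2. More than one spatial dimension.** The gauge that we use and the link with the Chaplygin gas go back to Hoppe and Bordemann–Hoppe [BH]. Local well-posedness for (2.1) with $d=2$ is proved in [AAR] when $dX$ is injective. Wong [Wo] proved breakdown for axially symmetric solutions. Bahouri, Marachli, and Perelman [BMP] constructed equivariant blowup solutions asymptotic to the Simons cone. These breakdown results assume symmetry. Since (2.1) is polynomial, the Cauchy–Kovalevskaya theorem produces local analytic solutions with singular points, but it gives no stability under smooth perturbations. Stable shock formation without symmetry is due to Alinhac [Al2] and Christodoulou [Ch]; see [LS, AS] for later developments. That theory rests on genuine nonlinearity and excludes the Chaplygin gas.

**1.5.3. Weakly hyperbolic equations.** At corank one, our spacelike condition is an analog of effective hyperbolicity [IP]. Weights that lose a fixed number of derivatives appear in [Ol, CJS, Ni], and Iwasaki [Iw] treated nonlinear effectively hyperbolic equations by Nash–Moser iteration. We do not invoke these results. Equation (2.1) is a system with further multiple characteristics, and at corank $q\ge2$ all of its characteristics coincide. Our convergence argument is in the spirit of Nash–Moser and Bona–Smith [BS]. The idea of tolerating a top-order loss that is independent of the order comes from [Al2, Ch].

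### 1.6. Notation and conventions for constants

Repeated indices are summed, and $d$ applied to a function denotes its spatial differential. We write $A\approx B$ if $cB\le A\le CB$. The constants $c,C>0$ depend only on the background solution and on fixed auxiliary choices. In Sections 3 and 4 they are **independent of the parameters $h$ and $m$**. Constants $C_m$ may also depend on $m$, on $\gamma$, and on the $C^{m+2}(\Sigma)$ norms of $X$ and $X_t$, but not on $h$.

## 2. Setup of the problem and basic definitions

### 2.1. The equations

Let $\Sigma$ be a closed connected manifold of dimension $d\ge2$ with a volume form $\varpi$. We use local coordinates in which $\varpi=da^1\wedge\dots\wedge da^d$. The unknown is a map $X:[0,T]\times\Sigma\to\mathbb R^n$ with $n\ge d$. The target may also be a quotient of $\mathbb R^n$ by a discrete group of translations. Set
$$v=X_t,\quad P=dX,\quad Q=dv,\quad g=P^TP,\quad G=\operatorname{adj}g,\quad F=P_1\wedge\dots\wedge P_d .$$
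Thus $|F|^2=\det g$, and $G=(\det g)g^{-1}$ where $g$ is invertible. We write $|\zeta|_G^2=G^{ij}\zeta_i\zeta_j$. The equation is
$$X_{tt}=\mathcal N(X):=\partial_i\big(G^{ij}\partial_jX\big). \tag{2.1}$$
It has two interpretations.

**Membranes.** Let $n=d+1$. A *membrane solution* is a solution of (2.1) that satisfies
$$v\cdot dX=0,\qquad |v|^2+|F|^2=1. \tag{2.2}$$
Where $F\ne0$, the map $(t,X)$ into Minkowski space induces the metric $-|F|^2dt^2+g$, whose wave operator is $|F|^{-2}(-\partial_t^2+\partial_iG^{ij}\partial_j)$. This operator annihilates $t$ and $X$, so $(t,X)$ is a timelike minimal immersion. Any initial immersion with normal velocity $|v|<1$ satisfies (2.2) for the choice $\varpi=\mathrm{vol}_g/\sqrt{1-|v|^2}$.

**The Chaplygin gas.** Let $n=d$, so that $F$ is the scalar $J=\det P$. Where $J>0$, equation (2.1) is the Lagrangian form of the Euler equations with density $\rho=1/J$ and pressure $-1/\rho$. The form $\varpi$ is the mass distribution.

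### 2.2. The symmetric hyperbolic form

Define $c^i(P)y=P_1\wedge\dots\wedge y\wedge\dots\wedge P_d$, with $y$ in the $i$th slot. The derivative of $F$ in a direction $B$ is $c^iB_i$, and $\partial_i[c^i(dX)]=0$. Computing the variation of $\frac12\int|F|^2\varpi$ in two ways gives $\mathcal N(X)=(c^i)^T\partial_iF$. Hence $u=(v,F)$ satisfies
$$u_t=\mathcal A^i(P)\,\partial_iu,\qquad \mathcal A^i=\begin{pmatrix}0&(c^i)^T\\ c^i&0\end{pmatrix}. \tag{2.3}$$
We denote by $\mathcal A^i_B$ the derivative of $\mathcal A^i$ at $P$ in the direction $B$.

Since $c^i\partial_jX=\delta^i_jF$, we also have
$$\mathcal N(X)\cdot dX=\tfrac12\,d|F|^2 . \tag{2.4}$$
Thus the two-form $d(v\cdot dX)$ is conserved. We call $X$ *irrotational* if it vanishes, that is, if $P^TQ$ is symmetric. Membrane solutions are irrotational.

### 2.3. Spacelike singular points

A point $p=(t,a)$ is *singular* if $P$ has a kernel there. Its *corank* $q$ is the dimension of the kernel.

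**Definition 2.1 (Spacelike singular points).** We treat two cases.

*Case I: $X$ is irrotational.* The singular point $p$ is spacelike if
$$|Qe|^2>\big|Qe\cdot(dP)e\big|_G\qquad\text{for all }0\ne e\in\ker P, \tag{2.5}$$
where $Qe\cdot(dP)e$ is the covector with components $Qe\cdot(\partial_iP)e$.

*Case II: $n=d$, with arbitrary vorticity.* The singular point $p$ is spacelike if $|J_t|>|dJ|_G$.

Both conditions involve only the Cauchy data at time $t$. Both are open, and both are invariant under time reversal.

Near a singular point of a membrane solution we have $|v|\approx1$. Thus $\mathbf n=v/|v|$ is a smooth unit normal, and we set $J=\det(P,\mathbf n)$, so that $|J|=|F|$.

**Lemma 2.2 (The spacelike condition for membranes).** *Let $p$ be a singular point of a membrane solution. If $q\ge2$, then $p$ is spacelike if and only if $d\mathbf n$ is injective on $\ker P$. If $q=1$, then $p$ is spacelike if and only if $|J_t|>|dJ|_G$. At a first singular time, $p$ is spacelike if and only if $(X,\mathbf n)$ is an immersion at $p$.*

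*Proof.* Since $|v|$ is maximal at $p$, we have $Q=d\mathbf n$ there. If $q\ge2$, then $G(p)=0$, which proves the first claim.

Let $q=1$. Let $e$ span $\ker P$, and let $\hat e$ be a unit vector orthogonal to $\mathbf n$ and to the range of $P$. Since $P^TQe=Q^TPe=0$, we have $Qe=\alpha\hat e$ for some $\alpha$. Expanding the determinant gives $\partial J=\beta\,\hat e\cdot(\partial P)e$ at $p$ for every space or time derivative $\partial$, with a fixed $\beta\ne0$. So $J_t=\alpha\beta$, and (2.5) is equivalent to $|J_t|>|dJ|_G$.

At a first singular time, $J$ does not change sign near $p$ on that time slice. Hence $dJ(p)=0$, and the condition reduces to $\alpha\neq 0$. ∎

## 3. Geometric constructions

### 3.1. The main cancellation

For injective $P$, let $P^+=g^{-1}P^T$. The Cartesian gradient of $u$ is $\nabla u=du\,P^+$.

**Lemma 3.1 (Cancellation of the terms that lose a derivative).** *Let $P$ be injective, let $B\in\mathrm{Hom}(\mathbb R^d,\mathbb R^n)$, and let $U=(U_1,\dots,U_d)$ with $U_i\in\mathbb R^n\oplus\Lambda^d\mathbb R^n$. Then*
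$$\big|\mathcal A^i\,UP^+B_i+\mathcal A^i_BU_i\big|\le C\,|UP^+|\,|c^iB_i| . \tag{3.1}$$
*Moreover, for every $P$ and every covector $\zeta$, the operator norm of $\mathcal A^i\zeta_i$ is at most $|\zeta|_G$.*

*Proof.* For $S\in GL_d$ we have $F(PS)=(\det S)F(P)$. Differentiating in $P$ gives $c^i(PS)S_i^j=(\det S)c^j(P)$, and therefore
$$\mathcal A^i(PS)(US)_i=(\det S)\,\mathcal A^i(P)U_i . \tag{3.2}$$
It follows that replacing $(P,B,U)$ by $(PS,BS,US)$ multiplies both sides of (3.1) by $|\det S|$. So we may assume that $P$ has orthonormal columns. Then $|UP^+|=|U|$.

Write $B=PS+B^\perp$, where now $S=P^+B$. Differentiating (3.2) at the identity gives
$$\mathcal A^i_{PS}U_i+\mathcal A^i(US)_i=(\operatorname{tr}S)\mathcal A^iU_i .$$
The left side of (3.1) therefore equals $|(\operatorname{tr}S)\mathcal A^iU_i+\mathcal A^i_{B^\perp}U_i|$. On the other hand, $c^iB_i=(\operatorname{tr}S)F+\sum_ic^iB_i^\perp$ is an orthogonal sum. Hence
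$$|c^iB_i|^2=(\operatorname{tr}S)^2+|B^\perp|^2, \tag{3.3}$$
and (3.1) follows.

Taking $B=y\otimes\zeta$ in (3.3) gives $|\zeta_ic^iy|\le|\zeta||y|$. This is the last claim for orthonormal $P$. It extends to injective $P$ by (3.2), and to all $P$ by continuity. ∎

### 3.2. The background and the admissible maps

Fix a smooth solution $\bar X$ on $[0,\bar T]\times\Sigma$ whose singular points are all spacelike, in Case I or in Case II. We allow $\bar T=0$, in which case $\bar X$ is just a pair of Cauchy data. Extend it by $\bar X(t)=\bar X(\bar T)+(t-\bar T)\bar v(\bar T)$ for $t>\bar T$.

Fix $C_0$ such that $\|\mathcal N(X)\|_{C^1}\le C_0-1$ whenever $\|X-\bar X(t)\|_{C^3}\le1$ for some $t\le\bar T+1$. For a small parameter $h>0$, set
$$\delta=h^4,\qquad\lambda=h^{-5}.$$

**Definition 3.2 (Admissible maps).** Let $\varepsilon\in(0,1]$ be the constant fixed in Lemma 3.4. A smooth map $X$ on $[0,T']\times\Sigma$, with $T'\le\bar T+\varepsilon$, is *$h$-admissible* if at each time
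$$\|X-\bar X\|_{C^3}+\|v-\bar v\|_{C^2}\le\varepsilon,\qquad\|v_t\|_{C^1}\le C_0,$$
and, in Case I, $|d(v\cdot dX)|\le\delta$. It need not solve any equation.

Let $\mu$ be the least singular value of $P$ relative to a fixed metric on $\Sigma$, and let $\mu_\delta=\mu+\delta$. For admissible maps, $\mu_\delta$ is bounded and uniformly Lipschitz.

Fix finitely many vectorfields $Z$ that span $T\Sigma$ everywhere. We write $Z^I$ for a string of $|I|$ of them, and $|Z^jf|^2=\sum_{|I|=j}|Z^If|^2$. Let $m\ge2$ be an integer.

### 3.3. The truncated Cartesian gradient

Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Using the Hilbert–Schmidt norm, define
$$\chi=\chi_0(\delta^2|P^+|^2),\qquad\Xi=\chi\,du\,P^+ .$$
Both are set to zero at singular points.

**Lemma 3.3 (Bounds for $\Xi$).** *For admissible $X$, we have $\mu_\delta\le C\delta$ wherever $\chi\ne1$, and*
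$$|\Xi|\le C\mu_\delta^{-1},\qquad|\Xi_t|+|d\Xi|\le C\mu_\delta^{-2},\qquad|Z^j\Xi|\le C_m\mu_\delta^{-1}\delta^{-j}\quad(j\le m).$$

*Proof.* We have $|P^+|\approx\mu^{-1}$. This gives the first claim, and it shows that $\mu\approx\mu_\delta$ on the support of $\chi$.

Write $P=OR$, where $O$ has orthonormal columns and $R$ is symmetric with $R\ge c\mu$. Then $(P+B)^+=R^{-1}(O+BR^{-1})^+$ for small $B$. So the $j$th derivative of $P^+$ with respect to $P$ is $O(\mu^{-1-j})$. The bounds follow from the chain rule. ∎

### 3.4. The weight

**Lemma 3.4 (A time function that crosses the singular set).** *If $\varepsilon$ is small enough, then for every small $h$ and every $h$-admissible $X$ there is a smooth function $\Psi$ such that*
$$\Psi_t-|d\Psi|_G\ge c\,\mu_\delta^{-1},\qquad0\le\Psi\le C\log\delta^{-1},\qquad|Z^j\Psi|\le C_m\delta^{-j}\quad(1\le j\le m). \tag{3.4}$$

*Proof.* **Step 1: a symmetric matrix near each singular point.** Let $p$ be a singular point of $\bar X$ with $t\le\bar T$. In Case I, define in local coordinates
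$$M=\tfrac12(Q^TP+P^TQ)+KP^TP . \tag{3.5}$$
For $\bar X$ at $p$, irrotationality shows that $M$ vanishes on $E=\ker\bar P(p)$. We choose $K$ so large that $M$ is positive definite on $E^\perp$ there.

Now restrict to a small neighborhood of $p$ and take $\varepsilon$ small. Then $M$ has $q$ small eigenvalues, whose unit eigenvectors $e$ are close to $E$, and its other eigenvalues are at least $c$. For these $e$,
$$M_t(e,e)=|Qe|^2+O(|Pe|),\qquad dM(e,e)=Qe\cdot(dP)e+O(|Pe|),$$
and $|Pe|$ is small. So (2.5) gives
$$M_t(e,e)-|dM(e,e)|_G\ge c . \tag{3.6}$$
Also, $M=(Q+KP)^TP+O(\delta)$ by admissibility. Applying this to the least singular vector of $P$ shows that the eigenvalues $\kappa_j$ of $M$ satisfy
$$\min_j|\kappa_j|\le C\mu_\delta . \tag{3.7}$$

In Case II, let $M$ be the $1\times1$ matrix $\pm J$, with the sign chosen so that $M_t>0$. Then (3.6) and (3.7) hold as well.

**Step 2: the local weight.** Set $\Psi_p=\operatorname{tr}\operatorname{arsinh}(M/\delta)$. Then $|\Psi_p|\le C\log\delta^{-1}$. In an orthonormal eigenbasis $e_j$, any first derivative is given by
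$$\partial\Psi_p=\operatorname{tr}\big[(M^2+\delta^2)^{-1/2}\partial M\big]=\sum_j(\kappa_j^2+\delta^2)^{-1/2}\,\partial M(e_j,e_j).$$
The eigenvalues that are not small contribute $O(1)$. By (3.6), (3.7), and the triangle inequality,
$$\partial_t\Psi_p-|d\Psi_p|_G\ge c\mu_\delta^{-1}-C .$$
For the higher derivatives, write
$$(M^2+\delta^2)^{-1/2}=\frac2\pi\int_0^\infty(M+i\sigma)^{-1}(M-i\sigma)^{-1}\,ds,\qquad\sigma=\sqrt{\delta^2+s^2}.$$
Each resolvent has norm at most $\sigma^{-1}$. Differentiating under the integral gives $|Z^j\Psi_p|\le C_m\delta^{-j}$.

**Step 3: gluing.** Choose finitely many smooth cutoffs $\phi_p\ge0$, supported in such neighborhoods, with $\sum\phi_p\ge1$ near the compact singular set of $\bar X$ in $[0,\bar T]\times\Sigma$. Elsewhere $\mu\ge c$ if $\varepsilon$ is small. Put
$$\Psi=\sum_p\phi_p\Psi_p+\Lambda(1+t)\log\delta^{-1}.$$
The terms in which a derivative falls on $\phi_p$ are $O(\log\delta^{-1})$. So (3.4) holds for a large constant $\Lambda$. ∎

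## 4. The basic energy inequality

### 4.1. Damping and weighted norms

Define
$$\mathcal D=\sum_{|I|=m}(Z^I)^*Z^I,\qquad\nu=\lambda^{-2m}=h^{10m},$$
where adjoints are taken with respect to $\varpi$. The operator $\mathcal D$ is nonnegative, self-adjoint, and elliptic of order $2m$. With $\gamma$ to be fixed below, let
$$\omega=e^{-\gamma\Psi},\qquad\|f\|_\omega^2=\int_\Sigma\omega|f|^2\,\varpi .$$

For small $h$ and $0\le j\le m$, we have
$$\lambda^{-j}\|Z^jf\|_\omega\le C_m\big(\|f\|_\omega+\nu^{1/2}\|Z^mf\|_\omega\big), \tag{4.1}$$
and the same inequality holds with $\omega$ replaced by $\omega\mu_\delta^{-2}$. Indeed, both weights have logarithmic gradient $O(\delta^{-1})$. They are therefore comparable to constants on balls of radius $\lambda^{-1}=h\delta$. We apply the standard interpolation inequality, rescaled, on each ball of a covering with bounded overlap, and we sum.

### 4.2. The linear system and its energy

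Let $X$ be $h$-admissible and let $u=(v,F)$. We consider $Y$ and $z=(z_1,z_2)$ satisfying
$$\begin{gathered}Y_t=z_1,\qquad z_2=c^i\partial_iY+\mathsf r,\\ z_t=\mathcal A^i\partial_iz+\mathcal A^i_{dY}\partial_iu+f+\nu\Big(-\mathcal Dz_1+\sum_{|L|\le m}Z^Lf_L,\ 0\Big),\end{gathered} \tag{4.2}$$
where $\mathsf r$, $f$, and $f_L$ are sources. The term $\mathcal A^i_{dY}\partial_iu$ is the one that loses a derivative.

**Definition 4.1 (Energy and dissipation).** Set $w=(w_1,w_2)=z-\Xi Y$, and
$$\mathcal E=|w|^2+\mu_\delta^{-2}|Y|^2+\nu\mu_\delta^{-1}|Z^mY|^2,$$
$$\mathbb E=\int_\Sigma\omega\,\mathcal E\,\varpi,\qquad\mathbb D_0=\int_\Sigma\omega\,\mu_\delta^{-1}\mathcal E\,\varpi,\qquad\mathbb D=\mathbb D_0+\nu\|Z^mz_1\|_\omega^2 .$$

By Lemma 3.3, $|z|^2\le C\mathcal E$. Also $\mathbb E\le C\mathbb D_0$. Hence (4.1) gives
$$\lambda^{-j}\big(\|Z^jz_1\|_\omega+\|\mu_\delta^{-1}Z^jY\|_\omega\big)\le C_m\mathbb D^{1/2}\qquad(0\le j\le m). \tag{4.3}$$

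**Proposition 4.2 (Energy inequality).** *There is a constant $\gamma$, independent of $m$, such that if $h$ is small relative to the constants $C_m$, then*
$$\frac{d\mathbb E}{dt}+\frac12\mathbb D\le C_m\Big(\mathbb E+\|f\|_\omega^2+\|\mu_\delta^{-1}\mathsf r\|_\omega^2+\nu\sum_L\|f_L\|_\omega^2\Big). \tag{4.4}$$

*Proof.* **Step 1: the equation for $w$.** Substitute $z=w+\Xi Y$ into (4.2). The undamped terms that contain $dY$ are
$$\chi\big(\mathcal A^i\,du\,P^+\partial_iY+\mathcal A^i_{dY}\partial_iu\big)+(1-\chi)\mathcal A^i_{dY}\partial_iu .$$
By Lemma 3.1, the first group is bounded by $C\mu_\delta^{-1}|z_2-\mathsf r|$. The other new terms are $\mathcal A^i(\partial_i\Xi)Y-\Xi_tY-\Xi z_1$. By Lemma 3.3, they are bounded by $C\mu_\delta^{-1}\mathcal E^{1/2}$. Hence
$$w_t-\mathcal A^i\partial_iw=f+\nu\Big(-\mathcal Dz_1+\sum_LZ^Lf_L,\ 0\Big)+O\big(\mu_\delta^{-1}\mathcal E^{1/2}+\mu_\delta^{-1}|\mathsf r|+(1-\chi)|dY|\big). \tag{4.5}$$

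**Step 2: differentiating the energy.** Multiply (4.5) by $2\omega w$ and integrate by parts. The derivatives of $\omega$ contribute at most
$$-\gamma\int\omega\,(\Psi_t-|d\Psi|_G)|w|^2\,\varpi,$$
by the last claim of Lemma 3.1. We differentiate the other two parts of $\mathbb E$ using $Y_t=z_1$, $|\partial_t\mu_\delta|\le C$, and $\Psi_t\ge c\mu_\delta^{-1}$. This yields
$$\begin{aligned}\frac{d\mathbb E}{dt}+c\gamma\,\mathbb D_0\le{}&C\,\mathbb D_0+2\nu\|\mu_\delta^{-1}Z^mY\|_\omega\|Z^mz_1\|_\omega+C\big(\mathbb E+\|f\|_\omega^2+\|\mu_\delta^{-1}\mathsf r\|_\omega^2\big)\\&+\mathrm I+\mathrm{II}+\mathrm{III},\end{aligned} \tag{4.6}$$
where
$$\mathrm I=C\int\omega(1-\chi)|w||dY|\,\varpi,\qquad\mathrm{II}=-2\nu\int\omega\,w_1\cdot\mathcal Dz_1\,\varpi,\qquad\mathrm{III}=2\nu\sum_L\int\omega\,w_1\cdot Z^Lf_L\,\varpi .$$

**Step 3: the singular layer.** Where $\chi\ne1$ we have $\mu_\delta\le C\delta$. By (4.3) with $j=1$,
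$$\mathrm I\le C\delta^{3/2}\|\mu_\delta^{-1/2}w\|_\omega\|\mu_\delta^{-1}dY\|_\omega\le C_m\delta^{3/2}\lambda\,\mathbb D=C_mh\,\mathbb D .$$

**Step 4: the damping.** Let $\Xi_1$ be the first component of $\Xi$. For $|I|=m$, the Leibniz rule, (3.4), and Lemma 3.3 give
$$\omega^{-1}Z^I(\omega w_1)=Z^Iz_1-\Xi_1Z^IY+\mathcal R_I,\qquad|\mathcal R_I|\le C_m\sum_{j<m}\delta^{j-m}\big(|Z^jz_1|+\mu_\delta^{-1}|Z^jY|\big).$$
Since $\nu^{1/2}\delta^{j-m}=h^{m-j}\lambda^{-j}$, inequality (4.3) gives $\nu^{1/2}\|\mathcal R_I\|_\omega\le C_mh\,\mathbb D^{1/2}$. Therefore
$$\mathrm{II}\le-2\nu\|Z^mz_1\|_\omega^2+C\nu\|\mu_\delta^{-1}Z^mY\|_\omega\|Z^mz_1\|_\omega+C_mh\,\mathbb D .$$
The same computation shows that $\nu^{1/2}\|\omega^{-1}(Z^L)^*(\omega w_1)\|_\omega\le C_m\mathbb D^{1/2}$ for $|L|\le m$. So
$$\mathrm{III}\le\tfrac14\mathbb D+C_m\nu\sum_L\|f_L\|_\omega^2 .$$

**Step 5: the choice of $\gamma$.** The two cross terms in (4.6) and $\mathrm{II}$ are together at most $C\,\mathbb D_0+\nu\|Z^mz_1\|_\omega^2$. The total coefficient of $\mathbb D_0$ on the right is thus a constant $C$ that is independent of $m$ and $\gamma$. Fix $\gamma$ with $c\gamma\ge C+1$. Then take $h$ so small that the terms $C_mh\,\mathbb D$ sum to at most $\frac14\mathbb D$. This gives (4.4). ∎

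By (3.4), we may now fix an integer $\Gamma\ge2$, **independent of $m$**, such that
$$h^{2\Gamma-8}\le\omega\le1 . \tag{4.7}$$

**Corollary 4.3 (Estimate for the linearized equation).** *If $X$ is $h$-admissible, $h$ is as in Proposition 4.2, and $Y_{tt}-\mathcal N'(X)Y+\nu\mathcal DY_t=f$, then*
$$\|Y(t)\|_{L^2}+\|Y_t(t)\|_{L^2}\le C_mh^{-\Gamma}\big(\|Y(0)\|_{H^m}+\|Y_t(0)\|_{L^2}+\|f\|_{L^2([0,t]\times\Sigma)}\big).$$

*Proof.* Let $z=(Y_t,c^i\partial_iY)$. Since the second derivative of $F$ is symmetric, $(Y,z)$ solves (4.2) with source $(f,0)$ and with $\mathsf r=f_L=0$. Moreover,
$$\mathbb E(0)\le C_mh^{-8}\big(\|Y(0)\|_{H^m}^2+\|Y_t(0)\|_{L^2}^2\big).$$
The claim follows from (4.4), Gronwall's inequality, and (4.7). ∎

## 5. The number of derivatives, the approximating problem, and the bootstrap assumption

### 5.1. The number of derivatives

Take $m=\Gamma$, so that $\nu=h^{10\Gamma}$. Fix an integer
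$$k\ge\max\{4d+12,\ 2m+d+2\}.$$
For $k'\ge k$, let $N(k')=\lfloor3k'/2\rfloor$. We use the embedding $H^{k'}\subset C^{k'-d}$ and the inequalities
$$\tfrac12N(k')+2\le k'-d,\qquad k'+1\le\tfrac34N(k'). \tag{5.1}$$
On any time interval under consideration, we write $\langle Y\rangle_j=\sup_t(\|Y\|_{H^j}+\|Y_t\|_{H^j})$. Constants may now depend on $m$ and $k$.

### 5.2. The data and the approximating problem

Let $(X_0,X_1)$ be smooth data, irrotational in Case I. Their distance from the background is
$$\mathring\epsilon=\|X_0-\bar X(0)\|_{H^{N(k)+m}}+\|X_1-\bar v(0)\|_{H^{N(k)+m}}\le1 .$$
With these data we solve
$$X_{tt}+\nu\mathcal DX_t=\mathcal N(X). \tag{5.2}$$
The semigroup $e^{-t\nu\mathcal D}$ maps $H^{j-2}$ to $H^j$ with norm $O(t^{-1/m})$, which is integrable near $t=0$. So for fixed $h$, Duhamel's formula and a contraction argument give a local solution with $(X,v)$ continuous in $H^k\times H^k$. Moser's product estimates and Gronwall's inequality show that it is smooth, and that it persists while its $H^k\times H^k$ norm is bounded.

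### 5.3. The bootstrap assumption

We work in $[0,\bar T+\tau]$, where $0\le\tau\le\varepsilon$. We assume that, on a subinterval starting at $t=0$,
$$\langle X-\bar X\rangle_k\le\varepsilon_1 . \tag{BA}$$
Here $\varepsilon_1$ is chosen so that (BA) implies the first bound of Definition 3.2.

**Lemma 5.1 (Admissibility).** *For small $h$, a solution of (5.2) that satisfies (BA) is $h$-admissible.*

*Proof.* By (BA), $\nu\|\mathcal Dv\|_{C^1}\le C\nu\le1$. So $\|v_t\|_{C^1}\le C_0$. By (2.4),
$$\partial_t\,d(v\cdot dX)=-\nu\,d(\mathcal Dv\cdot dX).$$
In Case I this gives $|d(v\cdot dX)|\le C\nu\le\delta$. ∎

## 6. Pointwise estimates for the commuted equations

**Lemma 6.1 (Structure of the commuted system).** *Let $X$ solve (5.2), with $\langle X-\bar X\rangle_{k'}\le B$ for some $k'\ge k$. Let $N=N(k')$ and $1\le|I|\le N$. Then $Y=Z^IX$ and $z=Z^Iu$ satisfy (4.2), with*
$$|f|\le C\sum_{j=1}^N\big(|Z^jX|+|Z^ju|\big),\qquad|\mathsf r|\le C\sum_{j=1}^N|Z^jX|,\qquad|f_L|\le C\sum_{j=0}^{N+m-1}|Z^jv|,$$
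*where $C$ depends on $k'$ and $B$.*

*Proof.* Equation (5.2) gives $u_t=\mathcal A^i(dX)\partial_iu-\nu(\mathcal Dv,0)$. Apply $Z^I$. The terms in which all of $Z^I$ falls on $u$, or on a single factor $dX$, produce $\mathcal A^i\partial_iz+\mathcal A^i_{dY}\partial_iu$.

Every other term of $Z^I(\mathcal A^i\partial_iu)$, including the commutators $[Z^I,\partial_i]$, is a product of derivatives of $X$ and $u$ of orders between $1$ and $N$. At most one factor has order greater than $N/2+1$. The others are bounded, by (5.1). This proves the bound for $f$. The bound for $\mathsf r=Z^IF-c^i\partial_iZ^IX$ follows in the same way.

Finally, $[Z^I,\mathcal D]$ has order at most $N+2m-1$. It can therefore be written as $\sum_{|L|\le m}Z^L\mathcal P_L$, with operators $\mathcal P_L$ of order at most $N+m-1$. We take $f_L=-\mathcal P_Lv$. ∎

## 7. Energy estimates and improvement of the bootstrap assumption

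### 7.1. The top-order estimate

**Proposition 7.1 (A loss independent of the order).** *In the setting of Lemma 6.1, suppose that $X$ is $h$-admissible and that $h$ is small depending on $k'$ and $B$. Then*
$$\langle X-\bar X\rangle_N\le Ch^{-\Gamma},$$
*where $C$ depends on $k'$, $B$, and the $H^{N+m}$ norms of the data.*

*Proof.* Let $\mathbb E_N$ and $\mathbb D_N$ be the sums of the energies and dissipations of $(Z^IX,Z^Iu)$ over $1\le|I|\le N$. Lemma 6.1 gives
$$\|f\|_\omega^2+\|\mu_\delta^{-1}\mathsf r\|_\omega^2\le C\,\mathbb E_N .$$
Each derivative of $v$ of order between $1$ and $N+m-1$ is a derivative of order at most $m-1$ of some $Z^Iv$. So (4.3) gives
$$\nu\|f_L\|_\omega^2\le C\lambda^{-2}(1+\mathbb D_N).$$
Sum (4.4) over $I$ and absorb $C\lambda^{-2}\mathbb D_N$ on the left. We obtain $\frac{d}{dt}\mathbb E_N\le C(1+\mathbb E_N)$. Since $\mathbb E_N(0)\le Ch^{-8}$, the claim follows from Gronwall's inequality and (4.7). ∎

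### 7.2. The main a priori estimates

Let $h_j=2^{-j}h_0$ and $\nu_j=h_j^{10\Gamma}$. Let $X^{(j)}$ solve (5.2) with $h=h_j$, and put $X^{(-1)}=\bar X$.

**Proposition 7.2 (Existence and convergence of the approximations).** *Suppose that $h_0$ is sufficiently small and that*
$$\mathring\epsilon+\tau^{1/2}\le h_0^{10\Gamma}. \tag{7.1}$$
*Then every $X^{(j)}$ exists on $[0,\bar T+\tau]$ and satisfies (BA). With $C$ independent of $j$ and $h_0$,*
$$\langle X^{(j)}-X^{(j-1)}\rangle_0\le Ch_j^{9\Gamma},\qquad\langle X^{(j)}-X^{(j-1)}\rangle_{k+1}\le Ch_j . \tag{7.2}$$

*Proof.* We argue by induction on $j$. Consider an interval on which $X^{(j)}$ satisfies (BA). By Lemma 5.1, $X^{(j)}$ is $h_j$-admissible there. The difference $Y=X^{(j)}-X^{(j-1)}$ solves
$$Y_{tt}-\mathcal N'(X^{(j)})Y+\nu_j\mathcal DY_t=\mathcal Q+\mathcal S,$$
where the Taylor remainder satisfies $|\mathcal Q|\le C(|ZY|+|Z^2Y|)^2$, and
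$$\mathcal S=(\nu_{j-1}-\nu_j)\mathcal DX_t^{(j-1)}\quad(j\ge1),\qquad\mathcal S=-\nu_0\mathcal D\bar v+\mathcal N(\bar X)-\bar X_{tt}\quad(j=0).$$
The expression $\mathcal N(\bar X)-\bar X_{tt}$ is bounded and vanishes for $t<\bar T$. So by (BA) and (7.1), the spacetime $L^2$ norm of $\mathcal S$ is $O(\nu_j)$. The data of $Y$ vanish for $j\ge1$ and are $O(\nu_0)$ for $j=0$.

Since $Y$ is bounded in $H^k$ and $k\ge4(d+3)$, interpolation gives
$$\|\mathcal Q\|_{L^2}\le C\|Y\|_{H^{d+3}}^2\le C\|Y\|_{L^2}^{3/2}.$$
Let $y(t)$ be the value of $\langle Y\rangle_0$ on $[0,t]$. Corollary 4.3 yields
$$y(t)\le Ch_j^{-\Gamma}\big(h_j^{10\Gamma}+y(t)^{3/2}\big). \tag{7.3}$$
The function $y$ is continuous, and $y(0)\le h_j^{10\Gamma}$. For small $h_0$, a continuity argument gives $y\le2Ch_j^{9\Gamma}$. This is the first bound in (7.2).

By Proposition 7.1, $\langle Y\rangle_{N(k)}\le Ch_j^{-\Gamma}$. Interpolating by means of (5.1), we find
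$$\langle Y\rangle_{k+1}\le C\big(h_j^{9\Gamma}\big)^{1/4}\big(h_j^{-\Gamma}\big)^{3/4}\le Ch_j . \tag{7.4}$$
These constants depend only on (BA) and on $\mathring\epsilon\le1$, not on the inductive step. Summing gives $\langle X^{(j)}-\bar X\rangle_k\le2Ch_0\le\varepsilon_1/2$. This strictly improves (BA), so $X^{(j)}$ extends to the whole interval. ∎

## 8. The limit, uniqueness, and the gauge conditions

**Proposition 8.1 (Existence and uniqueness).** *Under the assumptions of Proposition 7.2, equation (2.1) has a smooth solution $X$ on $[0,\bar T+\tau]\times\Sigma$ with the given data, and $\langle X-\bar X\rangle_k\le Ch_0$. Any smooth solution with the same data agrees with $X$ on their common interval. If $n=d+1$ and the data satisfy (2.2), then so does $X$.*

*Proof.* **Existence.** By (7.2), $(X^{(j)},X_t^{(j)})$ converges in $H^{k+1}$, uniformly in time. Suppose that it is bounded in $H^{k'}$ for some $k'\ge k$. Then Proposition 7.1 applies with $N(k')$ for all large $j$. The interpolation (7.4) then gives convergence in $H^{k'+1}$. By induction, the sequence converges in every Sobolev space.

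The limit solves (2.1), and is therefore also smooth in time. In Case I it is irrotational. Thus it is $h$-admissible for every small $h$.

**Uniqueness.** Let $Y$ be the difference of $X$ and another smooth solution with the same data. Then
$$Y_{tt}-\mathcal N'(X)Y+\nu\mathcal DY_t=\mathcal Q+\nu\mathcal DY_t .$$
So (7.3) holds for every small $h$, with a constant that depends on the two solutions but not on $h$. It follows that $y\le Ch^{9\Gamma}$. Letting $h\to0$ gives $Y=0$.

**Gauge conditions.** Let $\beta=v\cdot dX$ and $\mathsf e=\frac12(|v|^2+|F|^2-1)$. Equations (2.1) and (2.4) give
$$\beta_t=d\mathsf e,\qquad\mathsf e_t=\partial_i(G^{ij}\beta_j).$$
Hence $\varphi=\int_0^t\mathsf e\,dt'$ satisfies $\beta=d\varphi$ and $\varphi_{tt}=\partial_i(G^{ij}\partial_j\varphi)$, with zero data.

This says that $Y=(0,\varphi)$ solves the linearization of (2.1) at the map $(X,0)$ into $\mathbb R^{n+1}$. That map has the same $g$, $\mu$, and $\Psi$ as $X$, so Section 4 applies to it. Use Corollary 4.3 with $f=\nu\mathcal DY_t$ and with $m$ large. Letting $h\to0$ gives $\varphi=0$. ∎

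## 9. The singular set and the blowup of the curvature

**Proposition 9.1 (Persistence and structure of the singularity).** *Let $p$ be a spacelike singular point of corank $q$ of a membrane solution $\bar X$, at an interior time. There is a neighborhood $\mathcal I\times\mathcal U$ of $p$ with the following property.*

*Let $X$ be a membrane solution that is sufficiently close to $\bar X$ in $C^4$, relative to a nearby volume form. Then there are Lipschitz functions $t_1,\dots,t_q:\mathcal U\to\mathcal I$ whose graphs form the singular set of $X$ in $\mathcal I\times\mathcal U$. Off this set,*
$$\mu\approx\min_j|t-t_j(a)|,\qquad|F|\approx\prod_j|t-t_j(a)|,\qquad-\mathrm{Scal}\approx|F|^{-2}\mu^{-2}, \tag{9.1}$$
*where $\mathrm{Scal}$ is the scalar curvature of the induced Lorentzian metric.*

*Proof.* **The singular set.** Since $X$ is irrotational, the matrix (3.5) is
$$M=(Q+KP)^TP=P^T(Q+KP).$$
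For $\bar X$ at $p$, the map $Q+KP$ takes values in $\mathbf n^\perp$. It is injective: if it annihilates $e$, then $Me=0$, so $Pe=0$, so $Qe=0$, and then $e=0$ by (2.5).

Hence $(Q+KP)^T$ is uniformly invertible on $\mathbf n^\perp$, near $p$ and for $X$ near $\bar X$. The range of $P$ lies in $\mathbf n^\perp$. Consequently
$$\ker M=\ker P,\qquad|\det M|\approx|F|,\qquad\min_j|\kappa_j|\approx\mu .$$
By (3.6), the $q$ small ordered eigenvalues are Lipschitz and increase in $t$ at a rate $\approx1$. Fix a short interval $\mathcal I$. If $\mathcal U$ is small and $X$ is close to $\bar X$, each of these eigenvalues changes sign on $\mathcal I$. It therefore has a unique zero $t_j(a)$, which is Lipschitz in $a$, and $\kappa_j\approx t-t_j(a)$ in sign and size. This proves the first two estimates in (9.1).

**The curvature.** Write $v=\cos\theta\,\mathbf n$ and $J=\sin\theta$. Let $W=-d\mathbf n\,P^+$ be the shape operator of the time slice. The spacetime unit normal is $J^{-1}(\cos\theta,\mathbf n)$. So the second fundamental form $A$ of $(t,X)$ has components
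$$A_{tt}=-\theta_t,\qquad A_{ti}=-\partial_i\theta,\qquad A_{ij}=J^{-1}\,\mathbf n\cdot\partial_i\partial_jX .$$
Minimality reads $\theta_t=-J\operatorname{tr}W$. The Gauss equation then gives
$$-J^2\,\mathrm{Scal}=(\operatorname{tr}W)^2+|W|^2-2g^{ij}\partial_i\theta\,\partial_j\theta . \tag{9.2}$$
Each term on the right is $O(\mu^{-2})$. Also $|W|\ge c\mu^{-1}$, since $d\mathbf n$ is injective on $\ker\bar P(p)$.

If $q\ge2$, then $d\theta$ vanishes for $\bar X$ at $p$. So the last term in (9.2) is a small multiple of $\mu^{-2}$, and the lower bound follows.

If $q=1$, then $|J|\approx\mu$. The symmetric matrix $JW$ is a smooth function of $(P,\mathbf n,d\mathbf n)$, and it has rank one for $\bar X$ at $p$. Hence $-J^4\,\mathrm{Scal}$ is close to the value of $2(J_t^2-|dJ|_G^2)$ for $\bar X$ at $p$. That value is positive by Lemma 2.2. ∎

To identify the shape of the singularity, we use the following criterion of Saji, Umehara, and Yamada [SUY]. Let $\Phi:\mathbb R^{d+1}\to\mathbb R^{d+2}$ be a smooth germ with a smooth Euclidean unit normal $\mathbf m$, such that $(\Phi,\mathbf m)$ is an immersion. Let $\ell$ be a nonvanishing multiple of $\det(d\Phi,\mathbf m)$, and suppose that $\ell$ has a zero at $p$ with nonzero differential. Let $\eta$ be a vectorfield that spans $\ker d\Phi$ along $\{\ell=0\}$. Suppose that at $p$ we have $\eta\ell=0$ and $\eta\eta\ell\ne0$, and that $(\ell,\eta\ell)$ has rank two. Then, up to diffeomorphisms of source and target, $\Phi$ is the product of the identity of $\mathbb R^{d-1}$ with the swallowtail
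$$(s,y)\mapsto(3s^4+s^2y,\ 4s^3+2sy,\ y).$$
In that case we call $p$ a *swallowtail point*.

**Corollary 9.2 (Recognizing swallowtails).** *Let $p$ be a spacelike singular point of corank one of a membrane solution. Suppose that $dJ(p)=0$ and that the spatial Hessian of $J$ is nonzero on $\ker P$. Then $p$ is a swallowtail point of $\Phi=(t,X)$.*

*Proof.* The normal $\mathbf m$ is proportional to $(-|v|,\mathbf n)$. Since $d\mathbf n\ne0$ on $\ker P$, the map $(\Phi,\mathbf m)$ is an immersion. We may take $\ell=J$, and let $\eta$ be the eigenvector of $g$ for its least eigenvalue. At $p$ we have $J_t\ne0$, $\eta J=0$, and $\eta\eta J\ne0$. These three facts also give the rank condition. ∎

## 10. The main theorem

**Theorem 10.1 (Stable formation of singularities and continuation past them).** *Let $d\ge2$ and $\bar T\ge0$. Let $\bar X$ be a smooth solution of (2.1) on $[0,\bar T]\times\Sigma$ whose singular points are all spacelike, in Case I or in Case II.*

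**(a) Continuation.** *For some $\tau>0$, $\bar X$ extends uniquely to a smooth solution on $[0,\bar T+\tau]$ whose singular points are all spacelike.*

**(b) Stability.** *For each $l\ge4$ there is an integer $N_*$ with the following property. Let $(X_0,X_1,\varpi')$ be smooth, irrotational in Case I, and sufficiently close in $C^{N_*}$ to $(\bar X(0),\bar v(0),\varpi)$. Then (2.1), with the volume form $\varpi'$, has a unique smooth solution $X$ on $[0,\bar T]$ with data $(X_0,X_1)$. Its singular points are spacelike, and $X\to\bar X$ in $C^l([0,\bar T]\times\Sigma)$ as the data converge in $C^{N_*}$.*

**(c) Blowup.** *Suppose that $\bar X$ is a membrane solution and that the data satisfy (2.2). Then the solutions in (a) and (b) are membrane solutions. Near each singular point of $\bar X$ with $0<t<\bar T$, the solution $X$ is singular and satisfies (9.1). In particular, if $\bar X$ has a first singular time in $(0,\bar T)$, then $X$ has a nearby first singular time, and $\mathrm{Scal}\to-\infty$ at its singular points.*

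*Moreover, the following hold in every dimension $d\ge2$.*

**(d) Spheres.** *Let $\varrho''=-d\varrho^{2d-1}$ with $\varrho(0)=1$ and $\varrho'(0)=0$. Let $T>0$ satisfy $\varrho(T)\ne0$. Every membrane that starts sufficiently close to the unit sphere at rest continues smoothly on $[0,T]$. Near each zero of $\varrho$ in $(0,T)$, every label passes through exactly $d$ singular times, counted with corank, and the curvature blows up at these times. At time $T$, the membrane is an embedded sphere close to $a\mapsto\varrho(T)a$.*

**(e) Swallowtails.** *There is a nonempty open set of regular data for closed membranes whose solutions have a finite first singular time $T_*$ and continue smoothly past it. Every singular point at time $T_*$ is a swallowtail point. Along its label, $-\mathrm{Scal}\approx(T_*-t)^{-4}$ as $t\uparrow T_*$.*

**(f) The Chaplygin gas.** *Let $b>1$. Consider smooth data on $(\mathbb R/2\pi\mathbb Z)^d$, with arbitrary vorticity, that are sufficiently close to density $1$ and velocity $(b\cos x^1,0,\dots,0)$. The solution has a finite lifespan $T_*$ close to $\arcsin(1/b)$. As $t\uparrow T_*$, we have $\max\rho\approx(T_*-t)^{-1}$, while the flow map and the velocity remain smooth in Lagrangian coordinates.*

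*Proof.* **(a)** Apply Proposition 8.1 to the data of $\bar X$, with $\mathring\epsilon=0$ and $\tau=h_0^{20\Gamma}$. By uniqueness, the solution agrees with $\bar X$ on $[0,\bar T]$. The spacelike condition is open, so it persists after we decrease $\tau$.

**(b)** First let $\varpi'=\varpi$. Choose $k\ge l+d$ in Section 5, and apply Proposition 8.1 with $\tau=0$ and $h_0=\mathring\epsilon^{1/(10\Gamma)}$. Time derivatives are estimated from the equation. The singular points of $X$ are spacelike by openness and compactness.

In general, Moser's theorem [Mo] provides a diffeomorphism close to the identity that pulls $\varpi'$ back to $\alpha\varpi$, for a constant $\alpha$ close to $1$. A map $X$ solves (2.1) with the form $\alpha\varpi$ exactly when $X(\alpha t,\cdot)$ solves it with $\varpi$. So the general case follows from the special one, applied on the slightly longer interval given by (a).

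**(c)** Combine the last assertion of Proposition 8.1 with Proposition 9.1. The proof of that assertion applies with either volume form. Away from the singular set of $\bar X$, the map $dX$ remains injective by (b).

**(d)** On $\Sigma=S^d$ with its standard volume form, $\bar X=\varrho(t)a$ is a membrane solution, since $\varrho'^2+\varrho^{2d}=1$. It is singular exactly when $\varrho=0$. There the corank is $d\ge2$, and $\mathbf n=\pm a$. These points are spacelike by Lemma 2.2. Apply (b) and (c), covering $S^d$ by finitely many of the neighborhoods from Proposition 9.1.

**(e)** We prescribe the singular slice and solve in both time directions. Let $\mathsf E$ parametrize an ellipsoid with semiaxes $\alpha_1>\dots>\alpha_{d+1}$, and let $\mathbf n$ be its inward normal. Its normal curvature at $x$ in a unit direction $\xi$ is
$$\Big(\sum_i\xi_i^2\alpha_i^{-2}\Big)\Big(\sum_ix_i^2\alpha_i^{-4}\Big)^{-1/2}\le\alpha_1\alpha_{d+1}^{-2}.$$
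Equality holds only at the two ends of the longest axis, in the direction of the shortest axis. Set
$$X_0=\mathsf E+\alpha_{d+1}^2\alpha_1^{-1}\,\mathbf n,\qquad X_1=\sqrt{1-|F|^2}\;\mathbf n,$$
where $\varpi$ is a multiple of the area form of $\mathsf E$, so large that $|F|<1$. These data satisfy (2.2). They are singular only at the two vertices, with corank one. After orienting so that $J\ge0$, we have $dJ=0$ there.

The Hessian of $J$ is positive in the kernel direction. Indeed, the section through the longest and shortest axes is a line of curvature, and the curvature of this ellipse has a nondegenerate maximum at the vertex. Since $d\mathbf n$ is injective, the two points are spacelike. Also $J_t=-J\operatorname{tr}W\le0$ in the limit at these points, so $J_t<0$ there.

Apply (a) with $\bar T=0$, forward and backward in time. The two solutions join smoothly, because the equation determines all time derivatives at $t=0$. We obtain a membrane solution on $[-\tau,\tau]$ that is regular for $t<0$.

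Now apply (b) and (c), starting from $t=-\tau$. Every nearby solution has a first singular time, and its first singular points lie near the two vertices. At those points the corank is one, $dJ=0$, and the Hessian of $J$ is positive on $\ker P$. Corollary 9.2 and (9.1) give the claim.

**(f)** The map $\bar X=(a^1+b\cos a^1\sin t,\ a^2,\dots,a^d)$ solves (2.1), with $\bar J=1-b\sin a^1\sin t$. Its first singular points have $\sin t=1/b$ and $a^1=\pi/2$. There $d\bar J=0$ and $\bar J_t<0$, so they are spacelike in Case II.

Apply (a) and (b), with $X_0$ the identity and $\varpi'=\rho_0\,dx$, where $\rho_0$ is the initial density. Wherever $J$ is small, we have $J_t\approx-1$. Hence $J$ has a first zero at a time $T_*$ close to $\arcsin(1/b)$, and $\min J\approx T_*-t$.

For $t<T_*$, the map $X(t,\cdot)$ is a local diffeomorphism of the torus that is homotopic to the identity, and is therefore a diffeomorphism. It defines the classical Eulerian solution, whose density is $1/J$. This completes the proof. ∎

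## References

[AAR] P. T. Allen, L. Andersson, A. Restuccia, *Local well-posedness for membranes in the light cone gauge*, Comm. Math. Phys. 301 (2011).

[Al1] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).

[Al2] S. Alinhac, *Blowup of small data solutions for a quasilinear wave equation in two space dimensions*, Ann. of Math. 149 (1999).

[AS] L. Abbrescia, J. Speck, *The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow*, arXiv:2609.03101.

[BH] M. Bordemann, J. Hoppe, *The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics*, Phys. Lett. B 317 (1993).

[BMP] H. Bahouri, A. Marachli, G. Perelman, *Blow-up dynamics for the hyperbolic vanishing mean curvature flow of surfaces asymptotic to a Simons cone*, J. Eur. Math. Soc. 23 (2021).

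[Br] S. Brendle, *Hypersurfaces in Minkowski space with vanishing mean curvature*, Comm. Pure Appl. Math. 55 (2002).

[BS] J. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London A 278 (1975).

[Ch] D. Christodoulou, *The formation of shocks in 3-dimensional fluids*, EMS, 2007.

[CJS] F. Colombini, E. Jannelli, S. Spagnolo, *Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time*, Ann. Scuola Norm. Sup. Pisa 10 (1983).

[EH] J. Eggers, J. Hoppe, *Singularity formation for time-like extremal hypersurfaces*, Phys. Lett. B 680 (2009).

[EHHS] J. Eggers, J. Hoppe, M. Hynek, N. Suramlishvili, *Singularities of relativistic membranes*, Geom. Flows 1 (2015).

[IP] V. Ivrii, V. Petkov, *Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed*, Russian Math. Surveys 29 (1974).

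[Iw] N. Iwasaki, *Applications of the Nash–Moser implicit function theorem to nonlinear Cauchy problems*, Proc. Sympos. Pure Math. 45 (1986).

[KWZ] D.-X. Kong, C. Wei, Q. Zhang, *Formation of singularities in one-dimensional Chaplygin gas*, J. Hyperbolic Differ. Equ. 11 (2014).

[Li] H. Lindblad, *A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time*, Proc. Amer. Math. Soc. 132 (2004).

[LS] J. Luk, J. Speck, *The stability of simple plane-symmetric shock formation for three-dimensional compressible Euler flow with vorticity and entropy*, Anal. PDE 17 (2024).

[Mo] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[Ni] T. Nishitani, *Local energy integrals for effectively hyperbolic operators I, II*, J. Math. Kyoto Univ. 24 (1984).

[NT] L. Nguyen, G. Tian, *On smoothness of timelike maximal cylinders in three-dimensional vacuum spacetimes*, Classical Quantum Gravity 30 (2013).

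[Ol] O. A. Oleinik, *On the Cauchy problem for weakly hyperbolic equations*, Comm. Pure Appl. Math. 23 (1970).

[Sp] J. Speck, *Multidimensional nonlinear geometric optics for transport operators with applications to stable shock formation*, arXiv:1709.04509.

[SUY] K. Saji, M. Umehara, K. Yamada, *$A_k$ singularities of wave fronts*, Math. Proc. Cambridge Philos. Soc. 146 (2009).

[Wo] W. W. Y. Wong, *Singularities of axially symmetric time-like minimal submanifolds in Minkowski space*, J. Hyperbolic Differ. Equ. 15 (2018).
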